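\documentclass{amsart}

\usepackage{microtype}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Flat regions and the number of moves to unknot]{Flat regions in spanning discs and the number of moves to unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose an unknot is given by a diagram with $c$ crossings. Lackenby proved that $(236c)^{11}$ Reidemeister moves suffice to untangle it. We show that $O(c^6\log^2c)$ moves suffice. The proof removes a fixed proportion of the low-valence vertices of a spanning disc at once, and uses a nearly linear bound on the radius of a flat region in a fundamental disc. We also lower Suh's bound on elementary moves in a triangulation with $t$ tetrahedra from $2^{120t+14}$ to $t^22^{6t+13}$, and show that this bound cannot be made subexponential.
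\end{abstract}

\maketitle

\section{Introduction}

Suppose $K$ is an unknot, given either by a diagram with $c$ crossings or as a cycle in the 1-skeleton of a 3-manifold with $t$ tetrahedra. J.~Hass and J.~Lagarias showed that $K$ can be untangled by $2^{10^{11}c}$ Reidemeister moves in the first case and by $2^{10^7t}$ elementary moves in the second \cite{hl}. C.-H.~Suh lowered these numbers to $2^{10^5c}$ and $2^{120t+14}$ \cite{suh}. M.~Lackenby then proved the polynomial bound $(236c)^{11}$ for Reidemeister moves \cite{lackenby}, and later gave a polynomial bound for each link type \cite{lackenby2}. To our knowledge the exponent $11$ has not been improved.

Lackenby's proof starts from I.~Dynnikov's work on arc presentations \cite{dynnikov}, which builds on \cite{bm,cromwell}. An arc presentation with $n$ arcs divides a spanning disc into squares, and a vertex of valence $2$ or $3$ can be removed by an exchange of part of the knot. The disc may be exponentially large, but one exchange removes a whole family of normally parallel vertices. This is useful only if vertices of low valence are not too rare. Lackenby shows, by means of first-return maps, that a very large flat region would give the disc a torus summand. The outcome is a sequence of $O(n^8)$ exchanges, each costing $O(n^3)$ Reidemeister moves.

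We keep this strategy and change three things. First, we remove a fixed proportion of \emph{all} vertices of low valence, parallel or not, with a total of $O(n^3)$ Reidemeister moves. Second, a layered triangulation and a new counting argument bound the radius of a flat region by $O(n\log n)$, where \cite{lackenby} has $O(n^2)$. Third, we begin with a disc of weight $2^{O(n)}$. Then $O(n^3\log^2n)$ rounds are enough, and we obtain the bound $O(c^6\log^2c)$ (Theorem~\ref{thm:main}). No result of \cite{dynnikov} or \cite{lackenby} is assumed. Some diagrams need a quadratic number of moves \cite{hn}, and we do not close the remaining gap.

For elementary moves no polynomial bound is possible. A sharper estimate for Suh's spanning disc gives the bound $t^22^{6t+13}$, which is optimal up to the constant in the exponent (Theorem~\ref{thm:elem}).

In Section~\ref{sec:movies} we describe spanning discs by movies and relate these to normal surfaces. Section~\ref{sec:types} counts the types of vertices in a flat region. Section~\ref{sec:slides} explains how to simplify a movie and what this costs. Section~\ref{sec:fund} proves that there is a fundamental spanning disc and that its flat regions are small. The bounds are assembled in Section~\ref{sec:bound}.

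\section{Arc presentations and normal movies}\label{sec:movies}

\subsection{Arc presentations}
Let $\Pi$ be a round disc. We obtain $S^3$ from $\Pi\times\R/\Z$ by collapsing each circle $\{p\}\times\R/\Z$ with $p\in\partial\Pi$. The image of $\partial \Pi$ is the \emph{binding}, and the second coordinate is \emph{time}. An \emph{arc presentation} of size $n\ge4$ is a knot $K$ made of $n$ chords of $\Pi$, its \emph{arcs}, at distinct times. Their endpoints are its \emph{vertices}. Each arc has two vertices, and each vertex has two times.

\begin{defn}
Two arcs \emph{conflict} if their pairs of vertices meet or interleave. Two vertices \emph{conflict} if their pairs of times meet or interleave. A \emph{time slide} moves the times of the arcs continuously, so that conflicting arcs never have the same time. A \emph{binding slide} moves the vertices continuously along the binding, so that conflicting vertices never coincide.
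\end{defn}

Cut the time circle and regard time as height. Then $K$ becomes a polygon in $\Pi\times\R$, with a horizontal edge for each arc and a vertical \emph{stick} for each vertex. With the vertices in general position, its projection to $\Pi$ is a \emph{chord diagram} of $K$.

\begin{conv}
All implied constants are absolute. Two diagrams are \emph{close} if they are related by $O(n^3)$ Reidemeister moves through diagrams with $O(n^2)$ crossings. Two arc presentations are close if their chord diagrams are.
\end{conv}

\subsection{Movies}
The following is a combinatorial form of the foliated discs of \cite{dynnikov}.

\begin{defn}
Choose a finite subset of the binding consisting of the vertices of $K$, called \emph{boundary vertices}, and $w$ others, called \emph{interior vertices}. A \emph{movie} for $K$ of \emph{weight} $w$ assigns to all but finitely many times a set of disjoint chords joining these vertices. Every interior vertex must be the end of a chord, whose other end is its \emph{partner}. The set changes only by the following \emph{events}, one at a time:
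\begin{itemize}
\item each arc of $K$, at its own time, is either added (a \emph{birth}) or removed (a \emph{death});
\item two opposite sides of a convex quadrilateral are replaced by the other two (a \emph{saddle}).
\end{itemize}
The chords and quadrilaterals trace out a surface with boundary $K$. We require this surface to be a disc.
\end{defn}

An \emph{edge} is a chord together with a maximal time interval in which it is present, its \emph{life}. A \emph{face} is a saddle. These cells form a quadrangulation $G$ of the disc, whose boundary edges are the arcs of $K$. Each face has four distinct vertices, so every vertex $v$ has valence $d(v)\geq 2$. If there are $f$ faces, the traced surface has Euler characteristic $w+n/2-f$. Hence
\begin{equation}\label{eq:euler}
f=w+\frac n2-1,\qquad \sum_{v\text{ interior}}(4-d(v))+\sum_{v\text{ boundary}}(3-d(v))=4 .
\end{equation}
The second formula holds in any quadrangulated disc. A vertex is \emph{flat} if it is interior and has valence $4$. It is \emph{deep} if it and all its neighbours are flat.

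\subsection{Normal movies}
Regard $\Pi$ as a polygon with $3n$ sides. Each vertex $p$ of $K$ lies inside a very short side $\sigma_p$, and two further sides separate consecutive short ones. The \emph{band} of an arc $pq$ is the convex hull of $\sigma_p\cup\sigma_q$, at the time of that arc. Let $\Sigma$ be the union of the bands.

If $K$ has a movie, then its disc meets $\Sigma$ only in $K$, and so leaves $\Sigma$ on one side. Thus $\Sigma$ is an annulus, and cutting $S^3$ along it gives a solid torus $X$. The boundary of $X$ consists of two copies of $\Sigma$. The core $\lambda$ of one copy is essential in $\partial X$ and bounds a disc in $X$. Whenever $\Sigma$ has these properties, we use $X$ and $\lambda$ with this meaning.

\begin{defn}
A \emph{layering} is a cyclic sequence of triangulations of $\Pi$ by diagonals, called \emph{stages}, with no diagonal common to all of them. Each step either flips a diagonal or changes nothing. The arcs of $K$ are assigned, in their cyclic order, to distinct steps of the second kind, at which their bands are unions of two triangles.
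\end{defn}

Laying down a tetrahedron for each flip gives a triangulation of $S^3$ with the binding and $\Sigma$ as subcomplexes. It need not be simplicial. Cutting along $\Sigma$ gives a triangulation of $X$ in which $\lambda$ is a normal curve.

Let $D$ be a normal disc with boundary $\lambda$. It meets each stage in disjoint paths, which we straighten to chords. Consider the tetrahedron of a flip, and the four edges of the flipped quadrilateral. Six of the seven normal disc types meet just two of these edges, one type for each pair, and join the same two points before and after the flip. The seventh type meets all four edges and is a saddle. Performing these saddles in their order of stacking gives a movie for $K$, which we call \emph{normal}. It has two evident properties.
\begin{enumerate}
\item[(N1)] No chord has both ends on one side of $\Pi$, and no interior vertex lies on a side $\sigma_p$.
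\item[(N2)] In one step an interior vertex takes part in at most one saddle. It does so exactly when the side containing its partner changes.
\end{enumerate}

\section{Enumeration of vertex types}\label{sec:types}

The \emph{type} of an interior vertex of a normal movie records the side on which it lies and, for each stage, the side on which its partner lies. By (N2), vertices of one type have the same valence, and their edges correspond. By (N1), if two chords at one stage join the same two sides, then the vertices between them on one side are matched, in reverse order, with those between them on the other. In particular, the vertices of one type are consecutive on the binding.

The layering below is modelled on searching a balanced binary tree, with flips in the role of rotations as in \cite{stt}.

\begin{thm}[Counting types]\label{thm:types}
There is a layering for $K$ such that the deep vertices of any normal movie have $O(n\log n)$ types.
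\end{thm}

\begin{proof}
We build a layering with a distinguished triangle, the \emph{finger}, at each stage. At a flip, the finger must lie in the flipped quadrilateral both before and after. At other steps it may stay or move to an adjacent triangle.

A subpolygon with $k$ triangles that contains the finger can be changed to the fan at any corner $z$ in $O(k)$ steps. Move the finger to the first triangle at $z$. If the edge opposite $z$ is a diagonal of the subpolygon, flip it and keep the finger on the first of the two new triangles. Otherwise move to the next triangle at $z$. Repeat. The rules are reversible, so any triangulation of the subpolygon, with any position of the finger, is reached in $O(k)$ steps.

Fix a triangulation of $\Pi$ whose dual tree has diameter $O(\log n)$. For each arc $pq$ in turn, take the subpolygon formed by the triangles on the path from $\sigma_p$ to $\sigma_q$. Move the finger there, retriangulate so that the band appears, pause for one step, and undo all this. Finally pass through the fans at two adjacent corners of $\Pi$, which share no diagonal, and return. This gives a layering with $m=O(n\log n)$ stages. Call a triangle \emph{active} at a stage if it is the finger or is adjacent to it. At most four triangles are active at each stage, and a triangle is active when it is created.

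Let $v,v'$ be deep vertices of different types on one side, with no deep vertex between them. At some stage $i$ their partners lie on different sides. Their paths then enter a triangle $\Delta$ through one edge $e_0$ and leave through different edges $e_1,e_2$. Let $j$ be the latest stage, up to $i$, at which $\Delta$ was active. All flips between $j$ and $i$ occur beyond a single edge of $\Delta$.

Suppose they do not occur beyond $e_0$. Then the paths from $v$ and $v'$ part in the same way at stage $j$. Among paths that start at a deep vertex, enter through $e_0$ and leave through $e_1$, the one from $v$ is nearest the centre of $\Delta$. So $(j,\Delta,e_0,e_1)$ determines $v$.

Suppose they occur beyond $e_0$. Consider the paths that start at a flat vertex, enter through $e_1$ and leave through $e_0$. There is one, since the partner of $v$ is flat. Let $y$ be the starting vertex of the one nearest the centre of $\Delta$. This vertex is the same at stages $j$ and $i$, so it is determined by $(j,\Delta,e_0,e_1)$. At stage $i$ the partner of $y$ is $v$ or lies between $v$ and $v'$. As $y$ has four edges, there are at most four possibilities for the pair $v,v'$.

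Hence there are $O(m)$ such pairs, and $O(m+n)$ types of deep vertices.
\end{proof}

\section{Simplifying a movie by slides}\label{sec:slides}

\subsection{The cost of a slide}

\begin{lem}\label{lem:motion}
Suppose an isotopy of a knot projects to a motion of a closed planar polygon with $N$ edges, whose vertices are rational functions of bounded degree in the parameter. If the first and last projections are regular, they are related by $O(N^3)$ Reidemeister moves through diagrams with $O(N^2)$ crossings. If all but $k$ of the edges stay in general position with respect to one another, then $O(kN^2)$ moves suffice.
\end{lem}

\begin{proof}
After a small perturbation, the diagram changes by single Reidemeister moves, and only when a vertex meets an edge or three edges are concurrent. For a given triple of edges, this happens only at zeros of a nonzero polynomial of bounded degree. In the second case, only triples containing one of the $k$ edges contribute.
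\end{proof}

Tilting a stick costs at most one move, so sticks cause no difficulty in applying the lemma.

\begin{lem}\label{lem:cuts}
All chord diagrams of $K$ are close to one another and to those of the \emph{transpose} $K^T$, obtained by exchanging the binding and time circles. Moreover, cut the binding and reorder the vertices without reversing any conflicting pair. Then the resulting presentation is close to $K$.
\end{lem}

\begin{proof}
Fix cuts of both circles. By Lemma~\ref{lem:motion}, the positions of the vertices matter only up to closeness. After a projective map we may put them on the parabola $y=x^2$, with time as the coordinate $z$. Viewed along the $y$-axis, the polygon gives the usual grid diagram, in which vertical edges cross over horizontal ones. The half-turn $(x,y,z)\mapsto(z,-y,x)$ turns this into the grid diagram of $K^T$. Rotations are covered by Lemma~\ref{lem:motion}, so the chord diagrams of $K$ and $K^T$ are close.

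The chord diagram of $K$ does not depend on where the binding is cut. It is also unchanged if the arcs are reordered without reversing a conflicting pair. Applying these two remarks to $K^T$ proves the rest.
\end{proof}

A slide may carry part of the knot around the circle many times, so the next result does not follow directly from Lemma~\ref{lem:motion}. The canonical order in its proof is the acyclic orientation with a prescribed unique source, familiar from toric partial orders \cite{dmr}.

\begin{thm}[Bounding the cost of a slide]\label{thm:slide}
Two arc presentations related by a single binding slide, or by a single time slide, are close.
\end{thm}

\begin{proof}
By transposition it suffices to treat a binding slide. Cut the time circle, and let $u_0$ be a vertex of the lowest arc. Join two vertices of $K$ when they conflict. This graph is connected, since the two ends of an arc conflict.

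Give the binding length $1$, and let $x(v)\in[0,1)$ be the position of $v$ measured from $u_0$. Give the step from $u$ to an adjacent vertex $v$ the length in $(0,1)$ congruent to $x(v)-x(u)$. Let $\psi(v)$ be the least length of a path from $u_0$ to $v$. Then $\psi(v)\equiv x(v)\pmod 1$, and $0<|\psi(u)-\psi(v)|<1$ for adjacent $u,v$. During a slide $\psi$ varies continuously, so the sign of this difference is constant. Let $K^*$ be obtained by arranging the vertices in order of $\psi$. By Lemma~\ref{lem:cuts}, the presentations $K^*$ at the two ends of the slide are close. It remains to show that $K$ is close to $K^*$.

Let $L_j$ list the vertices with $\lfloor\psi\rfloor=j$ in increasing order, for $0\le j\le r$. Then $K^*$ has the order $L_0L_1\cdots L_r$. Adjacent vertices lie in equal or consecutive lists. If $u\in L_j$ is adjacent to $v\in L_{j+1}$, then $x(v)<x(u)$. So $K$ is close to the presentation with order $L_r\cdots L_1L_0$. Put
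\[
A_j=L_r\cdots L_{j+1},\qquad B_j=L_0\cdots L_{j-1}.
\]
For $j=1,\dots,r$ in turn, we pass from the cyclic order $A_jL_jB_j=B_jA_jL_j$ to $A_jB_jL_j$ by moving $A_j$ past $B_j$. This ends at $K^*$. We show that step $j$ costs $O(|L_j|n^2)$ moves, which proves the theorem.

Drop the index $j$. No vertex of $A$ conflicts with one of $B$. So for $a\in A$ and $b\in B$, the two heights of $b$ are both within the range of the stick at $a$, or both outside it. Conflicting vertices of $B$ behave alike in this respect. The set $B$ is connected, by shortest paths to $u_0$, and $u_0$ is outside. Hence no arc with an end in $B$ is level with any point of a stick of $A$.

Use a M\"obius flow to shrink $A$ to a tiny cluster on the circle, and do the same for $B$. Scale $A$ towards the centre by a factor $1-\epsilon$, rotate it past $B$, and scale it back. Take $\epsilon$ small, and $B$ so small that its convex hull misses the disc of radius $1-\epsilon$. Keep all heights fixed and all arcs straight.

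This is an isotopy. The sticks that stay on the circle meet no other arc. The set $A\cup L$ stays in convex position, so the sticks of $A$ miss all other arcs with both ends in $A\cup L$. They miss the remaining arcs because of their heights.

The arcs within $A$ move by projective maps, as do those within $B$, and these two families have disjoint projections. Every other arc has an end in $L$. So Lemma~\ref{lem:motion} applies with $k\le2|L|$.
\end{proof}

\subsection{Removing many vertices at once}
For a single vertex, the modifications below are those of \cite{dynnikov}. The point is to perform them for many vertices using only two slides.

\begin{thm}\label{thm:round}
Let $S$ be a set of interior vertices of valence at most $3$ in a movie of weight $w$, no two in a common face. Then some presentation of size $n$ close to $K$ has a movie of weight at most $w-2(|S|-n)$. If $S$ is a single vertex with at most one boundary neighbour, the weight can be made $w-2$.
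\end{thm}

\begin{proof}
During the life of an edge, events on opposite sides of it commute. Reordering them leaves $G$ unchanged and changes $K$ by a time slide. Steps 1 and 2 use only time slides, and Step 3 uses only binding slides. A succession of slides of one kind is a slide, so Theorem~\ref{thm:slide} gives closeness.

\emph{Step 1: reducing valence $3$ to valence $2$.}
Let $v\in S$ have valence $3$. Name its successive partners $a_1,a_2,a_3$ so that the chord $va_2$ separates $a_1$ from $a_3$. The edge $va_2$ begins and ends with saddles
\[
\{va_1,a_2x\}\to\{va_2,a_1x\},\qquad \{va_2,a_3y\}\to\{va_3,a_2y\},
\]
where $v,a_1,x,a_2,y,a_3$ are in cyclic order. Postpone the intervening events on the side of $a_1$ until after the second saddle. Advance those on the side of $a_3$ to before the first. The two saddles are now consecutive, and we replace them by
\[
\{a_2x,a_3y\}\to\{a_2y,a_3x\},\qquad \{va_1,a_3x\}\to\{va_3,a_1x\}.
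\]
This redivides a hexagon of $G$ and gives $v$ valence $2$. It does not affect the faces at other vertices of $S$, and still no face contains two of them. Do this for each such $v$.

\emph{Step 2: clearing the walls.}
Each $v\in S$ now has two edges $va$ and $vb$, which we call \emph{walls}. Both saddles at $v$ have $a,v,b$ as consecutive corners. The \emph{back} of $va$ is the open interval of the binding from $v$ to $a$ that misses $b$. A wall is \emph{clear} if no event during its life involves a vertex in its back. Here we count the two saddles that bound its life.

To clear a wall $\omega$ with back $I$, postpone the events in $I$ during its life until just after its final saddle. We claim that any other clear wall $\omega'$, with back $I'$, stays clear. New events can enter the life of $\omega'$ in only two ways.
\begin{itemize}
\item The wall $\omega'$ has no end in $I$ and is alive just after the final saddle of $\omega$. It may acquire events in $I$. As $\omega'$ is clear, the ends of $\omega$ are not in $I'$. So $I\cap I'=\emptyset$.
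\item The wall $\omega'$ has both ends in $I$ and is alive at the first saddle of $\omega$. It may acquire events outside $I$. Again the ends of $\omega$ are not in $I'$, so $I'\subset I$.
\end{itemize}
This proves the claim, and we can clear all the walls.

\emph{Step 3: removing the vertices.}
Take the vertices $v\in S$ in turn, skipping any whose two neighbours are both boundary vertices at that moment. Let $J_a,J_b$ be the lives of $va,vb$, and let $I_a,I_b$ be their backs. The binding reads $a\,I_a\,v\,I_b\,b\,I$ for some interval $I$.

Vertices of $K$ in $\{a\}\cup I_a$ have both their times in $J_b$. Those in $I_b\cup\{b\}$ have both their times in $J_a$. So a binding slide interchanges these two blocks. Delete $v$ and merge $b$ with $a$, so that the binding reads $I_b\,\bar a\,I_a\,I$. Let $\bar a$ play the part of $b$ during $J_a$ and the part of $a$ during $J_b$.

The chords remain disjoint, because $I_a$ is matched within itself during $J_a$, and $I_b$ during $J_b$. The two saddles at $v$ disappear and all other events persist. The new surface is connected and has the same Euler characteristic, so it is a disc. The weight has dropped by $2$. The other vertices of $S$ keep their two faces.

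Any other wall $\omega'$ stays clear. If its life lies within $J_a$, the events during its life involve only $I_b\cup\{b\}\cup I$, whose cyclic order is preserved. The case of $J_b$ is the same. Otherwise $\omega'$ is alive at a saddle of $v$. Its two ends then lie in just one of $I_a,I_b,I$, and the way it separates the vertices is unchanged.

In the final movie, every skipped vertex always has a boundary vertex as its partner. So at most $n$ vertices were skipped. For the last assertion, note that Step 1 gives $v$ no new neighbour.
\end{proof}

\begin{lem}\label{lem:finish}
If $K$ has a movie with $f$ faces, then its chord diagram can be made trivial by $O(fn^3)$ Reidemeister moves, through diagrams with $O(n^2)$ crossings.
\end{lem}

\begin{proof}
The size $n$ is even, and if $n=4$ there is at most one crossing. For $n\ge6$ we find a close presentation, of size $n$ or $n-2$, that has a movie with fewer faces. By Theorem~\ref{thm:round} we may assume that every interior vertex of valence at most $3$ has two boundary neighbours.

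A \emph{cut} is a path of one or two edges that joins distinct boundary vertices and is otherwise interior. Let $G_0$ be a smallest subdisc cut off by a cut, or $G_0=G$ if there are no cuts. No other cut lies in $G_0$, so its interior vertices have valence at least $4$. By \eqref{eq:euler}, at least four boundary vertices of $G_0$ have valence $2$ in $G_0$. One of them, $z$, is not on the cut. Let $zpyq$ be its face.

If $y$ is an interior vertex of $G$, removing this face leaves a disc with the same boundary length. Otherwise each of $py,yq$ is a boundary edge or is the cut defining $G_0$. As $f\ge2$, exactly one is a boundary edge, and removing the face leaves a disc with boundary length $n-2$.

Restrict the movie to this subdisc, letting each boundary edge be born or die at some moment of its life. This gives a movie for a presentation $K'$. Up to time slides of $K$ and $K'$, we may take the times of all four sides of the face to be very near its saddle. Then the two polygons differ only in a thin slab over the convex quadrilateral $zpyq$. There they follow complementary paths around its boundary. Flatten each path and straighten it to a segment. By Lemma~\ref{lem:motion} and Theorem~\ref{thm:slide}, $K$ and $K'$ are close.
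\end{proof}

\section{Existence of a fundamental disc with small flat regions}\label{sec:fund}

\subsection{A fundamental disc}
A nonzero solution of the matching equations in nonnegative integers is \emph{fundamental} if it is not the sum of two such solutions. We use the following form of Haken's normalization \cite{haken}, \cite[Chapter 3]{matveev}. Let $E$ be a properly embedded disc with essential boundary, in general position in a triangulated solid torus. Then there is a normal disc with essential boundary that meets each edge at most as often as $E$ does. It meets the 1-skeleton strictly less often if $E$ has a \emph{return}, that is, an arc in a face with both ends on one edge.

The next argument is essentially Schubert's \cite{schubert}; compare \cite{jo,suh}. We include it because we need control on each edge separately.

\begin{lem}\label{lem:fund}
Fix a layering, and let $E\subset X$ be a disc with boundary $\lambda$. There is a fundamental normal disc $D$ with boundary $\lambda$ that meets each edge at most as often as $E$ does. In particular, any movie can be replaced by the normal movie of a fundamental disc without increasing its weight.
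\end{lem}

\begin{proof}
An essential normal curve that meets each edge at most as often as $\lambda$ lies in the same copy of $\Sigma$, and so is $\lambda$. Normalization therefore preserves the boundary. Among discs with boundary $\lambda$ that meet each edge at most as often as $E$, choose $D$ meeting the 1-skeleton least often. We may take $D$ normal.

Suppose $D$ is a Haken sum $F_0+H_0$ of nonempty normal surfaces, placed so that their arcs in faces are straight. As $\lambda$ is not a nontrivial sum, one summand is closed. The intersection curves cut $F_0\cup H_0$ into \emph{patches}.

Perform regular switches along as many curves as possible, subject to the result being a union of two nonempty embedded surfaces $F$ and $H$ that cross along the remaining curves. Let $H$ be the closed one. Both are connected, for otherwise we could switch the curves on one component. No remaining curve separates both $F$ and $H$. Otherwise we could switch that curve, and then switch the self-intersections of the two resulting surfaces.

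Now $\chi(F)+\chi(H)=1$ and $H\subset S^3$, so $H$ is a torus or a sphere. If it is a torus, $D'=F$ is a disc. If it is a sphere, $F$ is a punctured torus or Klein bottle, and the curves are two-sided and nonseparating in $F$. They cut $F$ into a pair of pants containing $\lambda$ and some annuli. There is at least one annulus, since $H$ separates $S^3$. So the other two boundary curves of the pair of pants are distinct, and they bound disjoint discs in $H$. Attaching these discs gives an embedded disc $D'$.

In both cases $D'$ has boundary $\lambda$, uses each patch at most once, and omits some patch. By minimality it contains every point of $F_0\cup H_0$ on the 1-skeleton.

Take a generic point $z$ of an omitted patch in a face $V_1V_2V_3$. Say $z$ lies on an arc of $F_0$ that cuts off $V_1$. No arc of $F_0$ cuts off $z$ together with $V_2$ or $V_3$, and arcs of $H_0$ cut off $z$ together with at most one corner. So we may assume that no arc cuts off $z$ together with $V_3$. The broken line $V_1zV_2$ then crosses each arc ending on $V_1V_2$ once, and crosses no other arc. Since $z\notin D'$, the disc $D'$ meets this line less often than it meets $V_1V_2$. So $D'$ has a return, and normalizing it contradicts minimality.
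\end{proof}

\begin{defn}
A set $E$ of interior vertices of a normal movie is \emph{balanced} if the following holds for each stage and each pair of sides $\sigma,\sigma'$. As many vertices of $E$ lie on $\sigma$ with partner on $\sigma'$ as lie on $\sigma'$ with partner on $\sigma$.
\end{defn}

\begin{lem}\label{lem:balanced}
The movie of a fundamental disc $D$ has no nonempty balanced set.
\end{lem}

\begin{proof}
Let $E$ be such a set. At each stage, consider the paths starting at the vertices of $E$, oriented away from them. The route of a path is determined by its two end sides. So any route through one or more triangles is followed equally often in the two directions.

Take a flip, a disc type $\delta$ in its tetrahedron, and an edge $j$ of the flipped quadrilateral that $\delta$ meets. Let $x(\delta,j)$ count the paths that enter the quadrilateral through $j$ along a disc of type $\delta$. This number is the same before and after the flip. If $\delta$ meets just two edges $j,k$, then at one of these two stages it is the only type joining them. So $x(\delta,j)=x(\delta,k)$. By subtraction, the saddle type has equal values at adjacent edges. Thus $x(\delta)=x(\delta,j)$ is well defined. It is at most the corresponding coordinate of $D$.

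The number of arcs of a given type that $x$ places in a face is the number of paths following that arc type in one direction. Flips elsewhere do not change this number, since in one of the two directions the paths reach the face without meeting the flipped quadrilateral. On a band the number is zero. So $x$ is a nonzero solution of the matching equations with empty boundary, and it is a proper summand of $D$.
\end{proof}

\subsection{Flat regions}
A \emph{frame} at a flat vertex labels its edges $e_1,e_2,-e_1,-e_2$, the unit vectors of $\Z^2$, in one of the two cyclic orders. The frame is \emph{positive} if this is the order in time, and \emph{negative} otherwise.

Let $\omega$ be a framed vertex whose edge labelled $e$ ends at a flat vertex. Define $\omega e$ to be that vertex, with the frame of opposite sign in which this edge is labelled $-e$. Time crosses an edge clockwise about one end and anticlockwise about the other. So this is ordinary parallel transport in the square complex $G$. It is trivial around a face whose corners are flat.

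A \emph{stack} consists of all the vertices of one flat type, with corresponding frames. We write $\omega\sim\omega'$ for members of one stack. Order a positive stack in the direction of the binding and a negative stack in the opposite direction. Write $\omega+k$ for the member $k$ places above $\omega$, if there is one. Parallel chords match their ends in reverse order, so
\begin{equation}\label{eq:stack}
(\omega+k)e=(\omega e)+k\quad\text{whenever $\omega+k$ and $(\omega e)+k$ both exist.}
\end{equation}

That a large flat region produces a closed summand is Lackenby's idea \cite{lackenby}. We give a different proof, by counting. Below, $|\cdot|$ is the maximum norm on $\Z^2$.

\begin{thm}[Bounding flat regions]\label{thm:flat}
Suppose the framed deep vertices of a normal movie lie in at most $N$ stacks. Put $R=13000N$ and $Q=\{z\in\Z^2:|z|\le30R\}$. If there is a map $\Phi$ from $Q$ to framed deep vertices with $\Phi(z+e)=\Phi(z)e$ whenever $z,z+e\in Q$, then there is a nonempty balanced set.
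\end{thm}

\begin{proof}
The map $\Phi$ extends to a local homeomorphism $\varphi$ from the solid square to the disc $G$. Suppose $\varphi(z)=\varphi(z')$ for distinct lattice points of norm at most $5R$. Then $\varphi\circ g=\varphi$, wherever both sides are defined, for a lattice isometry $g$ taking $z$ to $z'$. This isometry preserves orientation, as $G$ is orientable. It is not a rotation, since its centre would lie inside the square and $\varphi$ would not be locally injective there. So it is a translation, and $z'-z$ is a \emph{period} of $\Phi$.

There are no two independent periods of norm at most $3R$. Otherwise the image of a fundamental domain would be closed under taking neighbours, and $G$ would have no boundary.

\emph{Step 1: an approximate period.}
Let $Y=\{z:|z|\le20R\}$. After moving the origin by at most $R$, we find a vector $u\ne0$ with $|u|\le 2R$ and a set of at most $6000N$ \emph{bad} points in $Y$, none on the coordinate axes, such that
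\begin{equation}\label{eq:approx}
\Phi(z)\sim\Phi(z+u)\quad\text{if a path in $Y$ with no bad point joins $z$ to $0$.}
\end{equation}
If $\Phi$ has a period of norm at most $2R$, let $u$ be one of least norm, and let no point be bad.

Otherwise $\Phi$ is injective on each translate of $Z=\{1,\dots,R\}^2$ in $Q$. Say that $z\in Y$ is \emph{bad for} $p\in Z$ if $\Phi(p+z)$ is the highest member of $\Phi(Z+z)$ in its stack. If it is not, let $\Phi(q+z)$ be the next higher member, and call $q$ the \emph{successor} of $p$ at $z$.

If neither $z$ nor $z+e$ is bad for $p$, then the two successors agree. Indeed, let the two gaps in height be $k$ and $k'$, with $k\le k'$ by symmetry. Then \eqref{eq:stack} gives $\Phi(q+z+e)=\Phi(p+z+e)+k$, so $k'=k$ and $q$ is also the successor at $z+e$.

Each $z$ is bad for at most $N$ points $p$. Since $Y$ has at most $1700R^2$ points, fewer than $R^2/3$ points $p$ have more than $6000N$ bad points. At most $(80R+1)N<R^2/3$ have a bad point on an axis. Choose $p$ of neither kind, let $q$ be its successor at $0$, and put $u=q-p$. Moving the origin to $p$ gives \eqref{eq:approx}. In this case $|u|<R$.

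\emph{Step 2: two lines with the same pattern.}
By symmetry assume $u=(u_1,u_2)$ with $u_1\ge u_2\ge0$. Let $(a,b)$ be the primitive vector in the direction of $u$. Put $h=a+b\le2a$, $L=u_1+u_2$ and $\ell(z)=az_2-bz_1$. For an integer $s$ let
\[
\gamma_s=\{z\in\Z^2: s\le\ell(z)<s+h\}.
\]
This is a monotone lattice path with one point $\gamma_s(i)$ on each line $z_1+z_2=i$, and $\gamma_s(i+L)=\gamma_s(i)+u$. Its steps before and after $z$ are determined by the \emph{phase} $\ell(z)-s$.

For $0\le s<aR$, the path $\gamma_s$ meets the vertical axis in $Y$, and $\gamma_s(0),\dots,\gamma_s(2L)$ lie in $Y$. Each point lies on $h$ of the paths. So for at least $aR-12000aN=1000aN$ of these $s$, the path $\gamma_s$ has no bad point. For such $s$, \eqref{eq:approx} applies to all of $\gamma_s\cap Y$.

For each such $s$, take the largest $k$ for which all of $\Phi(\gamma_s(i))+k$, $0\le i\le2L$, exist. By \eqref{eq:stack} these raised vertices form a path with the same steps. One of them is the top of its stack. Record that stack, the phase of the corresponding point, and whether its index is at most $L$.

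There are at most $2Nh\le4aN$ possible records, so two values $s<s'$ have the same record. Let $v$ be the difference of the two recorded points. Then $\ell(v)=s'-s$ and $\gamma_{s'}=\gamma_s+v$. The two raised paths pass through the same framed vertex with the same phase. They therefore coincide for the next $L$ steps or for the previous $L$ steps. Hence
\begin{equation}\label{eq:second}
\Phi(y)\sim\Phi(y+v)\quad\text{for $L$ consecutive points $y$ of $\gamma_s$.}
\end{equation}

\emph{Step 3: closing up.}
Say that stacks $S,S'$ \emph{fit along} $e$ if $\omega e\in S'$ for some $\omega\in S$. On the band $\mathcal B=\{s\le\ell<s'+h\}$, define $S(z)$ to be the stack of $\Phi(z)$ when $0\le z_1<u_1$, and extend $u$-periodically. By \eqref{eq:approx} on the vertical axis, $S(z)$ and $S(z+e)$ fit along $e$ whenever both points lie in $\mathcal B$.

On $\gamma_s\cap Y$ and $\gamma_{s'}\cap Y$, the stack $S(z)$ is that of $\Phi(z)$. So \eqref{eq:second} gives $S(y+v)=S(y)$ for all $y\in\gamma_s$, that is, whenever $y$ and $y+v$ both lie in $\mathcal B$. Thus $S$ extends to a function on $\Z^2/\Lambda$, where $\Lambda=\Z u+\Z v$. Every lattice edge has a $\Lambda$-translate in $\mathcal B$, so neighbouring stacks fit everywhere.

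The set $E=\{z:0\le z_1<u_1,\ s\le\ell(z)<s'\}$ is a fundamental domain for $\Lambda$. We claim that $\varphi$ is injective on it. Otherwise there is a period $d$ with $|d_1|<u_1$ and $|d_2|\le R+u_2$. In the second case of Step 1 this gives $|d|\le2R$, which was excluded. In the first case $d$ is either independent of $u$, or parallel to $u$ and shorter. Both are impossible.

Finally, fix a stage. For $z\in\Z^2/\Lambda$, let $e$ label the edge of the stack $S(z)$ that is alive at this stage. Since $S(z)$ and $S(z+e)$ fit, the living edge of $S(z+e)$ is labelled $-e$ and joins the same two sides in the opposite order. So $z\mapsto z+e$ is an involution that interchanges the side of a vertex with the side of its partner. Hence $\varphi(E)$ is balanced.
\end{proof}

\begin{lem}\label{lem:density}
Use the layering of Theorem~\ref{thm:types}. If the movie of a fundamental disc has weight $w$ and has $P$ interior vertices of valence at most $3$, then
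\[
w=O\bigl((P+n)\,n^2\log^2n\bigr).
\]
\end{lem}

\begin{proof}
Each type gives eight stacks, so we may take $N=O(n\log n)$ in Theorem~\ref{thm:flat}. Put $\rho=30R+1$. From a framed flat vertex, consider the paths that take at most $\rho$ steps in a direction $\pm e_1$ and then at most $\rho$ steps in a direction $\pm e_2$. If they met only flat vertices, they would define a map $\Phi$ as in Theorem~\ref{thm:flat}, since transport around flat faces is trivial. This would contradict Lemma~\ref{lem:balanced}.

So one of these paths reaches a nonflat vertex. Stop at the first one. The reversed path is determined by its first edge and $O(\rho^2)$ further choices. Hence $w=O(\rho^2\sum d(v))$, where the sum is over nonflat vertices. By \eqref{eq:euler},
\[
\sum_{v\text{ interior},\ d(v)\ge5}(d(v)-4)+\sum_{v\text{ boundary}}(d(v)-2)\le n+2P ,
\]
so that sum is $O(P+n)$.
\end{proof}

\section{Bounds on the number of moves to unknot}\label{sec:bound}

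We need the usual estimate for fundamental solutions \cite{hlp}. As in \cite{bo}, we apply Hadamard's inequality to the columns.

\begin{lem}\label{lem:hadamard}
Suppose a matrix has $k$ columns and rank $r$, and each column has at most four nonzero entries, all $\pm1$. Then the coordinates of a fundamental solution of the corresponding homogeneous system sum to at most $k(r+1)2^r$.
\end{lem}

\begin{proof}
All minors are at most $2^r$ in absolute value. By Cramer's rule, each extreme ray of the cone of nonnegative solutions contains an integer vector with at most $r+1$ nonzero entries, each at most $2^r$. A fundamental solution is a nonnegative combination of at most $k$ of these vectors. If some coefficient is at least $1$, the solution equals that vector. Otherwise all coefficients are less than $1$.
\end{proof}

\subsection{Bounding the number of Reidemeister moves}

\begin{lem}\label{lem:start}
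A diagram of the unknot with $c\ge1$ crossings is close to the chord diagram of an arc presentation of size $n\le8c$ that has a movie of weight $2^{O(n)}$.
\end{lem}

\begin{proof}
Add kinks to make the writhe zero, leaving $c'\le2c$ crossings. Take a small disc about each crossing. Join these discs by thin strips that run beside the edges of a spanning tree and miss the diagram. The result is a disc $\Pi$ whose boundary meets the diagram in $n=4c'$ points.

Take $\partial\Pi$ as the binding. Put the under-arcs at times near $0$, the over-arcs slightly later, and the arcs outside $\Pi$ at times near $1/2$. This is an arc presentation $K$ in which $\Sigma$ is the blackboard annulus. As the writhe is zero, the core $\lambda$ of either side of $\Sigma$ bounds a disc in $X$.

The arcs form three consecutive groups, and the bands in each group are disjoint. So each group lies in one triangulation of $\Pi$. Any two triangulations of $\Pi$ differ by $O(n)$ flips, so there is a layering with $O(n)$ tetrahedra. Lemmas~\ref{lem:fund} and~\ref{lem:hadamard} give a movie of weight $2^{O(n)}$.

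For closeness, put the vertices on a parabola and draw the inside arcs straight. Draw the outside arcs below the parabola, with three segments each. Lift each outside arc to its own height above the inside arcs, placing it higher than all arcs nested within it. Each can now be straightened to a chord in its own plane without meeting a stick. Apply Lemma~\ref{lem:motion}.
\end{proof}

\begin{thm}[Bounding Reidemeister moves to unknot]\label{thm:main}
There is a constant $C$ such that every diagram of the unknot with $c\ge2$ crossings can be taken to the trivial diagram by at most $Cc^6\log^2c$ Reidemeister moves. Every diagram in the sequence has at most $Cc^2$ crossings.
\end{thm}

\begin{proof}
Start with the presentation and movie of Lemma~\ref{lem:start}, and repeat the following round. Choose the layering of Theorem~\ref{thm:types} for the current presentation. By Lemma~\ref{lem:fund}, replace the movie with that of a fundamental disc. This does not move the knot or increase the weight $w$. Let $P$ be the number of interior vertices of valence at most $3$, and stop if $P<20n$.

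Otherwise, each of these $P$ vertices shares a face with at most nine others. So we can choose at least $P/10$ of them with no two in a common face. By Theorem~\ref{thm:round}, $O(n^3)$ Reidemeister moves lower the weight by at least $2(P/10-n)\ge P/10$. By Lemma~\ref{lem:density}, this is at least $w/(C_1n^2\log^2n)$ for an absolute constant $C_1$.

The initial weight is $2^{O(n)}$, so we stop after $O(n^3\log^2n)$ rounds. Lemma~\ref{lem:density} and \eqref{eq:euler} then show that the movie has $O(n^3\log^2n)$ faces, and Lemma~\ref{lem:finish} completes the untangling. Both parts use $O(n^6\log^2n)$ moves, through diagrams with $O(n^2)$ crossings, and $n\le8c$.
\end{proof}

\subsection{Bounding the number of elementary moves}
An \emph{elementary move} takes place within one tetrahedron. It inserts a vertex in an edge of a polygonal knot, or replaces two sides of a triangle otherwise disjoint from the knot by the third side, or is the inverse of one of these.

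Let $K$ be an unknot in the 1-skeleton of a compact 3-manifold with $t$ tetrahedra, with at most one edge in each face. We recall what is established in the proof of the main theorem of \cite{suh}. The knot bounds a disc made of \emph{twisted normal discs}. After the tetrahedra are truncated along $K$, this disc gives a fundamental solution of a system with at most $59t$ variables and one matching equation for each arc type in each interior face. If it consists of $k$ twisted normal discs, then $12k$ elementary moves take $K$ to a triangle.

We use these parts of the definition of a twisted normal disc.
\begin{itemize}
\item Each arc of its boundary in a face joins two different edges, a vertex and the opposite edge, or two different vertices.
\item Its boundary meets each edge in a connected or empty set, or in just the two endpoints.
\item Two of its arcs that abut the same component of its intersection with the 1-skeleton lie in different faces.
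\end{itemize}

\begin{thm}[Bounding elementary moves to unknot]\label{thm:elem}
Such a knot $K$ can be taken to a triangle in one tetrahedron by at most $t^22^{6t+13}$ elementary moves. There is an $\epsilon>0$ such that, for infinitely many $t$, some such knot in a triangulation of $S^3$ requires at least $2^{\epsilon t}$ moves.
\end{thm}

\begin{proof}
Discard the variables that vanish on Suh's disc. The solution remains fundamental. List the vertices and edges of a face in cyclic order as the corners of a hexagon. Arc types are then diagonals of the hexagon, and those that occur do not cross. So at most three occur in each face, and truncation does not increase this number. There are at most $2t$ interior faces, so the rank is at most $6t$.

A twisted normal disc has at most four arcs. If it contains no vertex, it has at most one arc in each face. If it contains $j\ge1$ vertices, it meets the 1-skeleton in at most $j+\binom{4-j}2\le4$ components. Two of its arcs in one face end on different components, so they have different types. Thus Lemma~\ref{lem:hadamard} applies, and the number of moves is at most
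\[
12\cdot59t\cdot(6t+1)\,2^{6t}\le t^22^{6t+13}.
\]

For the lower bound we use exponential growth under an Anosov map, in the spirit of \cite{hst}. Let $T$ be the genus one Heegaard torus of $S^3$, with a triangulation $\tau$, and let $\phi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T$. Fix a triangulation of $T\times[0,1]$ that restricts to $\tau$ and $\phi(\tau)$ on the two ends. Stack its images under $1,\phi,\dots,\phi^{k-1}$, and then the same layers in reverse order. Cap off with fixed triangulations of the two solid tori, one containing its core $K$ as an edge path with at most one edge in each face. This triangulates $S^3$ with $t=\Theta(k)$ tetrahedra and bounded edge and vertex degrees.

The middle torus contains the image $\gamma$ under $\phi^k$ of a fixed edge loop of class $(1,0)$. Its linking number with $K$ is at least $2^{k-1}$ in absolute value. Given a sequence of elementary moves, perturb $\gamma$ into general position, as a polygon with $O(1)$ segments. Each move changes the linking number by $O(1)$, and the final triangle has linking number $O(1)$ with $\gamma$. So the number of moves is at least a constant multiple of $2^k$.
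\end{proof}

\end{document}
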